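# Sharp bounds for systolic area, simplicial complexity and the number of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked how many groups have systolic area at most $T$. We show that, up to free factors $\mathbb Z$, the number is $\exp(\Theta(T\log^3T))$. We also prove that the simplicial complexity $\kappa$ and the systolic area $\sigma$ of every finitely presented group satisfy $\kappa\le C\sigma\log^2(2+\sigma)$, which is optimal. These are the sharp forms of the two main theorems of Babenko, Balacheff and Bulteau.

## 1. Introduction

A *Riemannian polyhedron* is a finite connected simplicial complex with compatible smooth Riemannian metrics on its closed simplices. Paths are finite concatenations of smooth arcs, each contained in a simplex. The *systole* $\operatorname{sys}X$ is the infimal length of a non-contractible loop. For a finitely presented group $G$, the *systolic area* and the *simplicial complexity* are
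$$\sigma(G)=\inf_X\frac{\operatorname{area}X}{(\operatorname{sys}X)^2},\qquad \kappa(G)=\min_X\#\{\text{triangles of }X\}.$$
Here $X$ has dimension at most $2$ and $\pi_1X\cong G$.

A group has *free index zero* if it has no free factor $\mathbb Z$. Let $\mathcal G_\sigma(T)$ be the set of isomorphism classes of groups of free index zero with $\sigma(G)\le T$. Gromov [Gr96, p. 337] asked how many groups have systolic area at most $T$. Since $\sigma(G*\mathbb Z)\le\sigma(G)$, this is a question about $|\mathcal G_\sigma(T)|$.

Logarithms are natural. The letters $c,C$ denote positive absolute constants, and $c_n,C_n$ depend only on $n$.

### Previous results

Rudyak and Sabourau [RS] proved $2^T\le|\mathcal G_\sigma(T)|\le\exp(CT^3)$ for large $T$. Babenko, Balacheff and Bulteau [BBB, Theorems 1.1 and 1.2] proved
$$\log|\mathcal G_\sigma(T)|\le CT\,e^{C\sqrt{\log T}}\qquad(T\ge2)$$
and, for groups of free index zero,
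$$2\pi\sigma(G)\le\kappa(G)\le C\sigma(G)\,e^{C\sqrt{\log(2+\sigma(G))}}.$$
To my knowledge these are the best bounds in the literature.

Sharper estimates are known for other invariants. Balacheff, Parlier and Sabourau [BPS] proved $\sigma(G)\ge c\,(b_1(G)+1)/\log^2(b_1(G)+2)$ for nontrivial groups of free index zero. Babenko and Moulla [BM] showed that such a group is the fundamental group of a complex with at most $576\,\sigma(G)$ vertices.

### New results

**Theorem A.** *For all sufficiently large $T$,*
$$\exp\big(cT\log^3T\big)\le|\mathcal G_\sigma(T)|\le\exp\big(CT\log^3T\big).$$
*The lower bound is attained by freely indecomposable finite-index subgroups of a single finitely presented group.*

**Theorem B.** *Every finitely presented group $G$ satisfies*
$$\kappa(G)\le C\,\sigma(G)\log^2\big(2+\sigma(G)\big).$$
*The reverse inequality holds, with another constant, for a sequence of groups with $\sigma\to\infty$.*

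Theorem B needs no hypothesis on free factors. Its upper bound is a case of the following statement.

**Theorem C.** *Let $n\ge2$. Let $X$ be a Riemannian polyhedron of dimension at most $n$, with $n$-dimensional volume $V$. Let $\rho:\pi_1X\to G$ be a homomorphism that kills every loop of length less than $1$. Then there are a subdivision $X'$ of $X$ and a surjective simplicial map $\phi:X'\to K$ such that:*

1. *$\phi_*:\pi_1X\to\pi_1K$ is onto, and $\rho$ factors through $\phi_*$;*
2. *$\phi$ is injective on at most $C_nV\log^n(2+V)$ of the $n$-simplices of $X'$.*

Theorem C also gives the optimal form of Gromov's inequality between simplicial height and systolic volume, in every dimension (Section 6).

### Methods and credit

The upper bounds combine Papasoglu's minimal separators [Pa] with the region-growing argument of [LR, GVY]. A discrete form of Papasoglu's method appears in [ABG], and the labelling in Section 3 is modelled on Alpert's colouring [Al].

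The closest recent work is that of Zhang [Zh]. He combines minimal separators with padded partitions to bound the zero-stratum of a separating filtration of a closed manifold, with a $\log^n$ loss, and deduces an estimate for real simplicial volume. Proposition 2.2 is a finite combinatorial counterpart of that bound. We use it on arbitrary polyhedra to recover the whole fundamental group.

For the lower bound we count finite covers and distinguish them by rigidity, a strategy used in [BGLM]. The rigidity comes from a line pattern with complete Whitehead graph, as studied by Cashen and Macura [CM]. Attaching cusps to a random graph is inspired by [BrM]. All the steps needed for Theorems A and C are proved below.

## 2. Partitions of finite metric spaces

Let $(S,d)$ be a finite metric space, with closed balls $B(p,r)$. Let $E$ be a finite family of nonempty subsets of $S$, each of diameter at most $1$.

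A *$D$-partition* is a partition of $S$ into parts of diameter at most $D$. It *cuts* a set if that set is not contained in one part. For $P\subset S$, let $E[P,r]$ be the family of members of $E$ that meet $\bigcup_{p\in P}B(p,r)$.

**Lemma 2.1.** *Let $\mathcal P$ be a $D$-partition that cuts as few members of $E$ as possible, and let $E'$ be the family of members it cuts. Let $r\ge0$, and let $\delta\ge1$ be an integer with $2(r+\delta)\le D$. Then for every nonempty $P\subset S$,*
$$|E'[P,r]|\le\frac{2\log(|P|+1)}{\delta}\,\big|E[P,r+\delta]\big|.$$

*Proof.* Write $P=\{p_1,\dots,p_N\}$, $M=|E[P,r+\delta]|$ and $\lambda=\log(N+1)/\delta$. We may assume $M>0$.

We choose balls $B_i=B(p_i,r_i)$ successively. Let $a_i(t)$ be the number of members of $E$ that meet $B(p_i,t)$ and miss $B_1\cup\dots\cup B_{i-1}$. On $[r,r+\delta]$ we have $0\le a_i\le M$, so $\log(a_i(t)+M/N)$ increases there by at most $\log(N+1)$. Hence for some $r_i\in\{r+1,\dots,r+\delta\}$ it increases by at most $\lambda$ between $r_i-1$ and $r_i$. Since $1-1/x\le\log x$,
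$$a_i(r_i)-a_i(r_i-1)\le\lambda\big(a_i(r_i)+M/N\big).\tag{1}$$

Put $U=\bigcup_iB_i$. The sum $\sum_ia_i(r_i)$ counts the members that meet $U$, so it is at most $M$.

Let $\mathcal Q$ consist of the nonempty sets among
$$B_i\setminus(B_1\cup\dots\cup B_{i-1})\quad(1\le i\le N),\qquad Q\setminus U\quad(Q\in\mathcal P).$$
This is a $D$-partition. Suppose $e\in E$ meets $U$, and let $B_i$ be the first ball it meets. If $e$ meets $B(p_i,r_i-1)$, then $e\subset B_i$, and $\mathcal Q$ does not cut $e$. By (1), the number of members that meet $U$ and are cut by $\mathcal Q$ is therefore at most
$$\sum_i\big(a_i(r_i)-a_i(r_i-1)\big)\le2\lambda M.$$

A member that misses $U$ is cut by $\mathcal Q$ exactly when it is cut by $\mathcal P$. By minimality, $\mathcal P$ also cuts at most $2\lambda M$ members that meet $U$. Every member of $E'[P,r]$ is among them. ∎

**Proposition 2.2.** *Let $n,\delta\ge1$ be integers. Put $D=6n\delta+2$ and $v=(2/\delta)^n|E|$. There are $D$-partitions $\mathcal P_1,\dots,\mathcal P_n$ such that at most $v\log^n(1+v)$ members of $E$ are cut by all of them.*

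*Proof.* Put $E_0=E$. Let $\mathcal P_k$ be a $D$-partition that cuts as few members of $E_{k-1}$ as possible, and let $E_k\subset E_{k-1}$ be the members it cuts. Applying Lemma 2.1 $n$ times gives
$$|E_n[P,r]|\le\Big(\frac{2\log(|P|+1)}{\delta}\Big)^n\big|E[P,r+n\delta]\big|\qquad(0\le r\le2n\delta+1).\tag{2}$$

Assume $E_n\ne\emptyset$. Let $P$ be a maximal subset of $\bigcup_{e\in E_n}e$ whose points are at pairwise distance greater than $2n\delta+1$. For $p\in P$, inequality (2) for the set $\{p\}$ and $r=0$ gives
$$|E[\{p\},n\delta]|\ge(\delta/2)^n.$$
These families are pairwise disjoint, so $|P|\le v$. By maximality, $E_n=E_n[P,2n\delta+1]$. Now (2) for the set $P$ gives $|E_n|\le v\log^n(1+v)$. ∎

## 3. The upper bounds

**Lemma 3.1.** *Let $X$ be an $n$-dimensional Riemannian polyhedron of volume $V$. For every sufficiently small $\eta>0$, it has a subdivision $X_\eta$ with at most $A_nV\eta^{-n}$ simplices of dimension $n$, in which every straight segment inside a simplex has length at most $\eta$. The constant $A_n$ depends only on $n$.*

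*Proof.* By uniform continuity of the metric $g$, after a preliminary subdivision every maximal simplex has affine coordinates whose Euclidean norm satisfies $\frac12|\xi|\le|\xi|_g\le|\xi|$. Cut each maximal simplex by the hyperplanes of the cubical grid of side $h=\eta/\sqrt n$ in these coordinates. On every other simplex, use all the cuts coming from maximal simplices that contain it.

This divides each open simplex into relatively open convex cells, and the boundary of each cell is a union of cells. Coning the boundary of each cell from an interior point, in order of increasing dimension, gives a simplicial subdivision $X_\eta$. It has the required bound on lengths.

At most $2^nVh^{-n}$ closed grid cubes lie in the interiors of the $n$-simplices, and each yields $2^nn!$ simplices of dimension $n$. There are $O_X(\eta^{1-n})$ other $n$-cells. Each of them has $O_X(1)$ cells in its boundary, because the finitely many Euclidean norms on a common face are comparable. The number of $n$-simplices is thus at most
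$$4^nn!\,n^{n/2}\,V\eta^{-n}+O_X(\eta^{1-n}).$$
Since $V>0$, we can take $A_n=2\cdot4^nn!\,n^{n/2}$. ∎

### Proof of Theorem C

If $\dim X<n$, take $K=X$. Otherwise choose a large integer $\delta$ and put $\eta=1/(100n\delta)$. Apply Proposition 2.2 to the vertex set of $X_\eta$, with the metric $d_X/\eta$ and with $E$ the family of $n$-simplices. We obtain partitions $\mathcal P_1,\dots,\mathcal P_n$, and Lemma 3.1 gives
$$v\le A_n(200n)^nV.$$

**The complex.** Let $X'$ be the barycentric subdivision of $X_\eta$. Label the barycentre of each simplex $\tau$ of $X_\eta$ as follows.

- If some $\mathcal P_k$ does not cut $\tau$, take the least such $k$. The label is $(k,Q)$, where $Q\in\mathcal P_k$ contains the vertices of $\tau$.
- Otherwise the barycentre gets a label of its own.

Two vertices with the same label are at distance at most $(6n\delta+4)\eta\le1/10$ in $X$.

A *cluster* is a connected component of the subgraph of the $1$-skeleton of $X'$ spanned by the vertices with a given label. Let $\phi$ send each vertex to its cluster. Let $K$ be the simplicial complex whose vertices are the clusters and whose simplices are the images of the simplices of $X'$.

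**Proof of (2).** An $n$-simplex of $X'$ is a flag $\tau_0\subset\dots\subset\tau_n$. Suppose some $\mathcal P_k$ does not cut $\tau_n$. Then every $\tau_i$ has a label $(k_i,Q_i)$ with $1\le k_i\le n$, so $k_i=k_j$ for some $i<j$. Since $\tau_i\subset\tau_j$, also $Q_i=Q_j$. The two barycentres are adjacent, so they lie in one cluster.

Thus $\phi$ can be injective on the flag only if all $n$ partitions cut $\tau_n$. The number of such flags is at most
$$(n+1)!\,v\log^n(1+v)\le C_nV\log^n(2+V).$$

**Proof of (1).** Every edge of $K$ is the image of an edge, and clusters are connected. So every edge loop of $K$ is the image of an edge loop of $X'$, and $\phi_*$ is onto.

Choose a vertex in each cluster and call it the centre. For each vertex $x$ of $X'$, choose a path $\beta_x$ in $X$ of length less than $1/9$ from the centre of its cluster to $x$. Take it constant if $x$ is the centre. For an oriented edge $xy$ put
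$$\omega_{xy}=\beta_x\cdot[x,y]\cdot\beta_y^{-1}.$$
This path has length less than $2/9+\eta<1/3$.

Call two paths with the same endpoints *equivalent* if $\rho$ kills the loop they form. This relation is compatible with concatenation. The hypothesis on short loops has two consequences:

- if $\phi(x)=\phi(y)$, then $\omega_{xy}$ is equivalent to a constant path;
- if two oriented edges have the same image in $K$, then their paths $\omega$ are equivalent.

So each oriented edge of $K$ determines an equivalence class of paths between centres. Every triangle of $K$ is the image of a triangle $xyz$ of $X'$, and $\omega_{xy}\omega_{yz}\omega_{zx}$ is null-homotopic.

Take a centre as base point. Concatenating these classes along edge loops and applying $\rho$ therefore defines a homomorphism $\psi:\pi_1K\to G$. Along an edge loop of $X'$ the paths $\beta_x$ cancel, so $\psi\circ\phi_*=\rho$. ∎

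### Proof of Theorem B

The trivial group has $\kappa=0$. Otherwise let $X$ be a Riemannian polyhedron of dimension at most $2$ with $\pi_1X=G$, scaled to have systole $1$. Apply Theorem C with $n=2$ and $\rho=\mathrm{id}$. By (1), $\phi_*$ is an isomorphism. By (2), $K$ has at most $C_2V\log^2(2+V)$ triangles. Taking the infimum over $X$ proves the inequality.

For optimality, Buser and Sarnak [BS] constructed closed hyperbolic surfaces of arbitrarily large genus $g$ with systole at least $c\log g$. Their fundamental groups have $\sigma\le Cg/\log^2g$, and they have $\kappa\ge4g/3$ by [BBB, Example 2]. Hence $\sigma\log^2(2+\sigma)\le C\kappa$ for these groups. The upper bound just proved shows that $\sigma\to\infty$. ∎

### Proof of the upper bound in Theorem A

By Theorem B, every $G\in\mathcal G_\sigma(T)$ is the fundamental group of a complex with at most $k=\lceil CT\log^2(2+T)\rceil$ triangles. Let $K_0$ be the union of its closed triangles. Then $G$ is the free product of a free group and the fundamental groups of the components of $K_0$. The free group is trivial, since $G$ has free index zero. So $K_0$ determines $G$.

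If $K_0$ is nonempty, it is described by a list of $k$ triples from a set of $3k$ vertices, with repetitions allowed. Hence
$$|\mathcal G_\sigma(T)|\le1+(3k)^{3k}\le\exp(CT\log^3T).\qquad∎$$

## 4. A rigid family of groups

Let $F$ be the free group on $a,b$, let $\mathcal T$ be its Cayley tree, and put
$$W=\{a,\ b,\ ab,\ ab^{-1}\}.$$
A *line* is an $F$-translate of the axis of some $w\in W$. Let $\mathcal L$ be the set of lines. No element of $W$ is a proper power, and no two are conjugate up to inversion. So $\mathcal L=\bigsqcup_{w\in W}F/\langle w\rangle$ as an $F$-set.

A line that reads consecutive letters $xy$ at a vertex uses the directions $x^{-1}$ and $y$ there. The four cyclic words give the pairs
$$\{a^{-1},a\};\quad\{b^{-1},b\};\quad\{a^{-1},b\},\ \{b^{-1},a\};\quad\{a^{-1},b^{-1}\},\ \{b,a\}.$$
Consequently:

> $(*)$ Any two distinct edges at a vertex of $\mathcal T$ lie on exactly one common line.

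Let $J$ be the free product of groups $\langle t_\ell\rangle\cong\mathbb Z/2$, one for each $\ell\in\mathcal L$. For a finite-index subgroup $H\le F$ define
$$G_H=J\rtimes H,\qquad ht_\ell h^{-1}=t_{h\ell}.$$
This is a finite-index subgroup of $G_F$.

The stabilizer $H_\ell$ of a line is infinite cyclic. Let $\ell_1,\dots,\ell_s$ represent the $H$-orbits of lines, and let $h_i$ generate $H_{\ell_i}$. Then
$$G_H\cong\langle H,t_1,\dots,t_s\mid t_i^2,\ [t_i,h_i]\rangle.\tag{3}$$
Indeed, $t_i\mapsto t_{\ell_i}$ and $t_{h\ell_i}\mapsto ht_ih^{-1}$ define mutually inverse homomorphisms.

For an oriented edge $e$ of $\mathcal T$, its *shadow* $U_e\subset\partial\mathcal T$ is the set of ends of rays that start with $e$. The complement of $U_e$ is the shadow of the reversed edge. For a clopen set $U\subset\partial\mathcal T$, let $\operatorname{cut}(U)$ be the number of lines with exactly one end in $U$.

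**Lemma 4.1.** *Let $U$ be a nonempty proper clopen subset of $\partial\mathcal T$. If $U$ is a shadow, then $\operatorname{cut}(U)=3$. Otherwise $\operatorname{cut}(U)\ge4$.*

*Proof.* By $(*)$, each edge lies on exactly three lines. This proves the first claim.

Suppose $U$ is not a shadow. By compactness there is a finite subtree $S$ such that $U$ is a union of shadows of edges leaving $S$. We use induction on the number of vertices of $S$. If $S$ is one vertex, then $U$ consists of two of the four shadows, and $\operatorname{cut}(U)=4$ by $(*)$.

Otherwise let $x$ be a leaf of $S$, and let $U_1,U_2,U_3$ be the shadows of the edges leaving $S$ at $x$. If all or none of them lie in $U$, we can delete $x$ from $S$. In the remaining case, after renumbering and possibly replacing $U$ by its complement, $U$ contains $U_1$ and misses $U_2\cup U_3$.

The set $U'=U\setminus U_1$ is nonempty, because $U$ is not a shadow. It is a union of shadows of edges leaving $S\setminus\{x\}$. So $\operatorname{cut}(U')\ge3$, by the first claim or by induction.

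Only the three lines with exactly one end in $U_1$ can count differently for $U$ and $U'$. By $(*)$, two of them end in $U_2$ and $U_3$, and these count for $U$ but not for $U'$. Hence $\operatorname{cut}(U)\ge\operatorname{cut}(U')+2-1\ge4$. ∎

**Proposition 4.2.** *Let $H,H'\le F$ have finite index.*

1. *If $G_H\cong G_{H'}$, then $H\backslash\mathcal T$ and $H'\backslash\mathcal T$ are isomorphic as unlabelled graphs.*
2. *$G_H$ is not a nontrivial free product. In particular it has free index zero.*

*Proof.* We use two standard facts.

- If a group acts freely and cocompactly on two locally finite trees, their boundaries are equivariantly homeomorphic. A nontrivial element fixes exactly two boundary points, the ends of its axis.
- In a free product, every torsion element is conjugate into a factor, and the centralizer of a nontrivial element of a factor lies in that factor.

Since $H$ is torsion-free, $J$ is the subgroup of $G_H$ generated by the torsion elements. Each nontrivial torsion element is $J$-conjugate to exactly one $t_\ell$. So $\mathcal L$, as an $H$-set, is the set of $J$-conjugacy classes of involutions.

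(1) An isomorphism $G_H\to G_{H'}$ therefore induces an isomorphism $\theta:H\to H'$ and a permutation $\pi$ of $\mathcal L$ with $\theta(H_\ell)=H'_{\pi\ell}$. Let $f$ be a $\theta$-equivariant homeomorphism of $\partial\mathcal T$. It sends the ends of $\ell$ to the ends of $\pi\ell$, so it preserves the function $\operatorname{cut}$. By Lemma 4.1 it permutes the shadows, and hence the oriented edges.

This permutation commutes with reversal, which corresponds to taking complements. An edge $e'$ immediately follows $e$ in a reduced path exactly when $U_{e'}$ is maximal among the shadows properly contained in $U_e$. So this relation is preserved too. The permutation is thus a $\theta$-equivariant automorphism of $\mathcal T$, and it descends to an isomorphism of the quotient graphs.

(2) Suppose $G_H=A_1*A_2$ with both factors nontrivial. Dividing by $J$ gives $H=\bar A_1*\bar A_2$, where $\bar A_i$ is the quotient of $A_i$ by the subgroup generated by its torsion elements.

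Each $t_\ell$ is conjugate into some $A_i$. Since $H_\ell$ centralizes $t_\ell$, the subgroup $H_\ell\le H$ is then conjugate into $\bar A_i$. This also shows that $\bar A_i\neq1$ if $A_i$ has torsion. If $A_i$ is torsion-free, then $\bar A_i=A_i\ne1$.

Realize $H=\bar A_1*\bar A_2$ as the fundamental group of two finite roses joined by an edge. In the universal cover, a lift of that edge divides the boundary into two nonempty clopen sets, and it lies on the axis of no $H_\ell$. Transporting one of these sets to $\partial\mathcal T$ gives a nonempty proper clopen set $U$ with $\operatorname{cut}(U)=0$. This contradicts Lemma 4.1. ∎

## 5. The lower bound in Theorem A

A pair of permutations $(\alpha,\beta)\in S_N^2$ defines a right action of $F$ on $[N]=\{1,\dots,N\}$. Let $H$ be the stabilizer of $1$.

**Proposition 5.1.** *For all sufficiently large $N$, at least half of the pairs $(\alpha,\beta)$ define a transitive action and satisfy*
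$$\sigma(G_H)\le10^6\,N/\log^2N.$$

*Proof.* Put $L=\frac1{240}\log N$. We take $N$ large, and in particular $L\ge2$. We will build a polyhedron with fundamental group $G_H$, area at most $13N$ and systole at least $L$.

**Step 1: a rose with cusps.** Let $R=F\backslash\mathcal T$ be the rose with vertex $o$ and two edges of length $1$. For each $w\in W$ take the annulus
$$(\mathbb R/|w|\mathbb Z)\times[0,L],\qquad\text{with metric }e^{-2y}dx^2+dy^2,$$
and attach its circle $y=0$ to $R$ along $w$ at unit speed. Call the result $Y$, and call the four circles $y=L$ its boundary.

The area of $Y$ is at most $6$, and its boundary has length $6e^{-L}$. Every point is joined to $o$ by a path of length at most $L+1$. The vertical projection $Y\to R$ is a homotopy equivalence, and at height $y$ it stretches lengths by at most $e^y$. Hence $\pi_1(Y,o)=F$ and $\operatorname{sys}Y\ge e^{-L}$.

Let $\Omega(t)\subset F$ be the set of elements represented by loops at $o$ in $Y$ of length at most $t$. These elements have word length at most $te^L$. We claim that
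$$|\Omega(t)|\le e^{25t}\qquad(t\ge1).\tag{4}$$

Consider such a loop. An *excursion* is a maximal open subarc outside $R$. An excursion of length $s$ stays at height at most $s/2$. Let $s_1,\dots,s_j$ be the lengths of the excursions longer than $1$, so that $j\le\sum s_i\le t$. The rest of the loop stays at height at most $1/2$, and its projection to $R$ has length at most $2t$.

The $i$-th long excursion projects to a path of length at most $s_ie^{s_i/2}\le e^{s_i}$ in the bottom circle of the annulus of some $w_i\in W$. Up to homotopy with fixed endpoints, this is a power $w_i^{k_i}$ preceded and followed by paths of length at most $1$, where $|k_i|\le e^{s_i}+2$. So the loop represents
$$u_0w_1^{k_1}u_1\cdots w_j^{k_j}u_j,\qquad\text{with }\sum|u_i|\le2t+2j\le4t.$$

Encode this expression using the letters of the words $u_i$, one new symbol for each $w_i^{\pm1}$, and the binary digits of each $|k_i|$. The number $|k_i|$ has at most $4s_i$ digits. We get a string of length at most $9t$ over an alphabet of $14$ symbols. There are at most $15^{9t}\le e^{25t}$ such strings, which proves (4).

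**Step 2: a random cover.** Choose $(\alpha,\beta)$ uniformly at random. Call $x\in[N]$ *bad* if $xg=x$ for some $g\in\Omega(4L)\setminus\{1\}$. We show that, with probability tending to $1$:

- (a) the action is transitive;
- (b) the four permutations given by the words $w\in W$ have at most $\sqrt N$ cycles in total;
- (c) there are at most $e^{110L}$ bad points.

For (a), the probability that a nonempty proper invariant subset exists is at most $\sum_{1\le k\le N/2}\binom Nk^{-1}=O(1/N)$.

For (b), each of the four permutations is uniformly distributed, so it has at most $1+\log N$ cycles on average. Markov's inequality gives (b).

For (c) we use the exposure argument of Broder and Shamir [BrS]. Let $g=g_1\cdots g_m$ be a reduced word with $1\le m\le N/2$. Reveal the points $x_i=xg_1\cdots g_i$ one at a time. If $x_0,\dots,x_{i-1}$ are distinct, then the value $x_{i-1}g_i$ has not yet been revealed, because the word is reduced. It is then uniform on a set of at least $N-m$ points, so it repeats an earlier point with probability at most $m/(N-m)$. Thus
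$$\Pr(xg=x)\le2m^2/N.$$
Elements of $\Omega(4L)$ have word length at most $4Le^L\le e^{3L}\le N/2$. By (4), the expected number of bad points is at most $e^{100L}\cdot2e^{6L}$. Markov's inequality gives (c).

Fix a pair satisfying (a)–(c). Let $p:Z\to Y$ be the associated connected $N$-sheeted cover, with the lifted metric. Then $p^{-1}(o)=[N]$, $\pi_1Z=H$ and $\operatorname{sys}Z\ge e^{-L}$.

**Step 3: stretching the short loops.** Let $\gamma$ be a non-contractible loop in $Z$ of length less than $L$. Join it to a point $x\in[N]$ by a path of length at most $L+1$. This gives a non-contractible loop at $x$ of length at most $3L+2\le4L$, so $x$ is bad. Hence $\gamma$ lies in the closed $2L$-neighbourhood of the set of bad points.

Let $O$ be the open $3L$-neighbourhood of the set of bad points. For $y\in Y$, fix a path from $y$ to $o$ of length at most $L+1$. Lifting this path gives an injection
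$$p^{-1}(y)\cap O\hookrightarrow\{xg:\ x\text{ bad},\ g\in\Omega(5L)\}.$$
By (c) and (4), we get $|p^{-1}(y)\cap O|\le e^{235L}$.

On a fine triangulation, choose a piecewise linear function $u:Z\to[1,e^{2L}]$ that equals $e^{2L}$ on the closed $2L$-neighbourhood of the bad points and equals $1$ outside $O$. Multiply the length element of $Z$ by $u$. No length decreases, and every non-contractible loop that was shorter than $L$ now has length at least $e^{2L}e^{-L}\ge L$. For every $y\in Y$,
$$\sum_{z\in p^{-1}(y)}u(z)\le\sum_{z\in p^{-1}(y)}u(z)^2\le N+e^{239L}\le2N.$$
Integrating over $Y$ and over its boundary, we find that the new metric satisfies
$$\operatorname{sys}Z\ge L,\qquad\operatorname{area}Z\le12N,\qquad\operatorname{length}\partial Z\le12Ne^{-L}.\tag{5}$$
We use this metric from now on.

**Step 4: adding the involutions.** The universal cover of $Y$ is $\mathcal T$ with one strip attached along each line. So the boundary circles $\partial_1,\dots,\partial_s$ of $Z$ correspond to the $H$-orbits of lines, and they represent the conjugacy classes of the elements $h_i^{\pm1}$ in (3). They also correspond to the cycles in (b), so $s\le\sqrt N$.

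Let $\Pi$ be the round projective plane of systole $L$, whose area is $2L^2/\pi$. Choose a projective line $\Lambda\subset\Pi$, a point $q\in\Lambda$, and points $z_i\in\partial_i$. Put
$$M_i=(\partial_i\times\Lambda)\cup(\{z_i\}\times\Pi)\subset\partial_i\times\Pi,$$
with the metric induced by the product. This is the $2$-skeleton of the product cell structure. So the inclusion induces an isomorphism $\pi_1M_i\cong\pi_1(\partial_i\times\Pi)=\mathbb Z\times\mathbb Z/2$.

Glue each $M_i$ to $Z$ along $\partial_i\times\{q\}=\partial_i$, and triangulate. The result is a two-dimensional Riemannian polyhedron $X$. By van Kampen's theorem and (3), $\pi_1X\cong G_H$. By (5), for large $N$,
$$\operatorname{area}X\le12N+12NLe^{-L}+\sqrt N L^2\le13N.$$

It remains to show that $\operatorname{sys}X\ge L$. The projections $M_i\to\partial_i$ define a retraction $r:X\to Z$ that does not increase lengths. Let $\gamma$ be a loop of length less than $L$. Either it lies in one $M_i$, or it is a concatenation of paths in $Z$ and of paths in the spaces $M_i$ with endpoints on $\partial_i$.

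In both cases, the $\Pi$-coordinate of each piece in $M_i$ is a loop of length less than $L$, hence contractible. So the piece is homotopic to its projection in $\partial_i\times\Pi$, and therefore in $M_i$. In the second case the homotopy fixes the endpoints. Thus $\gamma$ is homotopic to $r\circ\gamma$, which is contractible by (5).

We conclude that $\sigma(G_H)\le13N/L^2\le10^6N/\log^2N$. ∎

### End of the proof of Theorem A

Proposition 5.1 provides at least $(N!)^2/2$ pairs. For each of them, $H\backslash\mathcal T$ is the Schreier graph of the action, with $N$ vertices and $2N$ edges.

A pair is recovered from its unlabelled graph by numbering the vertices and giving each edge an orientation and a letter. So one unlabelled graph comes from at most $N!\,4^{2N}$ pairs. By Proposition 4.2, for large $N$ we obtain at least
$$\frac{N!}{2\cdot16^N}\ge\exp\Big(\tfrac12N\log N\Big)$$
pairwise non-isomorphic freely indecomposable groups with $\sigma\le10^6N/\log^2N$. All of them have index $N$ in $G_F$.

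For large $T$ take $N=\lfloor10^{-6}T\log^2T\rfloor$. Then $N\ge T$, so $10^6N/\log^2N\le T$. Therefore
$$\log|\mathcal G_\sigma(T)|\ge\tfrac12N\log N\ge cT\log^3T.\qquad∎$$

## 6. Further consequences

### Torsion

Put $t=|\operatorname{Tors}H_1(G;\mathbb Z)|$. By [BBB, Proposition 2.2], $\kappa(G)\ge2\log_3t$. Theorem B therefore gives, for large $t$,
$$\sigma(G)\ge c\,\frac{\log t}{(\log\log t)^2}.$$
This applies to $G=\mathbb Z/m$ with $t=m$. In [BBB] the denominator is $\exp(C\sqrt{\log\log t})$.

There are at most $m$ abelian groups of order $m$. So at most $\exp(CT\log^2T)$ finite abelian groups have $\sigma\le T$, a vanishing proportion of $\mathcal G_\sigma(T)$. I do not determine their exact growth rate; [BBB] gives the lower bound $\exp(cT)$.

### Higher dimensions

Let $n\geq2$ and $0\ne\mathbf a\in H_n(G;\mathbb Z)$. Consider connected oriented Riemannian $n$-pseudomanifolds $X$ with maps $f:X\to K(G,1)$ such that $f_*[X]=\mathbf a$ and $f$ kills all loops of length less than $1$. The *systolic volume* $\mathfrak S(\mathbf a)$ is the infimum of their volumes.

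The *simplicial height* $h(\mathbf a)$ is the least total number of simplices in a complex that maps to $K(G,1)$ with $\mathbf a$ in the image of its homology. Gromov [Gr83, 6.4.C″] proved $\mathfrak S\ge c_nh/\exp(C_n\sqrt{\log h})$.

**Corollary D.** *We have $h(\mathbf a)\le C_n\,\mathfrak S(\mathbf a)\log^n\big(2+\mathfrak S(\mathbf a)\big)$. The exponent $n$ is optimal.*

*Proof.* Apply Theorem C to $X$ with $\rho=f_*$, and write $\rho=\psi\circ\phi_*$. Realize $\psi$ by a map $\Psi:K\to K(G,1)$. Then $\Psi\circ\phi$ is homotopic to $f$. So the image under $\phi$ of the fundamental cycle of $X'$ is a simplicial cycle that maps to $\mathbf a$. The subcomplex supporting it has at most $2^{n+1}C_nV\log^n(2+V)$ simplices. Now take the infimum over $X$.

For optimality, take principal congruence covers $M$ of a closed oriented arithmetic hyperbolic $n$-manifold. They satisfy $\operatorname{sys}M\ge c_n\log\operatorname{vol}M$ [Gr96, 3.C.6]. Hence $\mathfrak S([M])\le C_n\operatorname{vol}M/\log^n\operatorname{vol}M$. On the other hand, the straightened $n$-simplices of any complex representing $[M]$ cover $M$, and each has bounded volume. So $h([M])\ge c_n\operatorname{vol}M$. ∎

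For a closed oriented aspherical $n$-manifold $M$, Poincaré duality shows that $H^*(M;\mathbb F)$ injects into the cohomology of any complex representing $[M]$. So Corollary D also bounds the sum of the Betti numbers of $M$ over any field $\mathbb F$.

For an $n$-dimensional lens space with fundamental group $\mathbb Z/m$, the fundamental class has $h\ge2\log_3m$ by [BBB, Section 6]. Its systolic volume is therefore at least $c_n\log m/(\log\log m)^n$ for large $m$. This improves the lower bound in [BBB, Theorem 1.4].
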